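\documentclass[tbtags,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{property}[theorem]{Property}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\GG}{\mathbb G}
\newcommand{\OO}{\mathcal O}
\newcommand{\Gr}{\mathcal G}
\newcommand{\Ot}{\widetilde\Omega}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\rk}{rk}

\begin{document}

\title[Alternating signs for quiver coefficients]
{Alternating signs for quiver coefficients, by way of the $K$-theory of affine Grassmannians}
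\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We attach integers to every invariant variety of nilpotent representations of a quiver, by a construction modeled on $k$-$K$-Schur functions. They expand the $K$-class of the variety in products of Grothendieck polynomials, and they are Buch's quiver coefficients when the quiver has no oriented cycle. We prove Buch's conjectures that the lowest coefficients are non-negative and that, for varieties with rational singularities, the coefficients alternate in sign. His finiteness conjecture holds under the same hypothesis and fails without it.
\end{abstract}

\maketitle

\section{Introduction and background}

Classes in $K$-theory tend to expand in Grothendieck polynomials, or in their duals, with signs that depend only on degree. Morse predicted such a pattern for Schubert varieties in affine Grassmannians \cite{Mo}, and Buch predicted one for degeneracy loci of quivers \cite{B08}. Here we carry the affine point of view over to quivers and use it to settle Buch's conjecture.

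\subsection{Grothendieck polynomials}

The stable Grothendieck polynomial $G_\mu$ is the signed generating function for set-valued tableaux of shape $\mu$ \cite{B02a}. It has the form
\begin{equation}\label{tri}
G_\mu=s_\mu+\text{terms of higher degree},
\end{equation}
and it represents the structure sheaf of a Schubert variety in a Grassmannian. Buch's Littlewood-Richardson rule shows that a product of these polynomials expands with alternating signs. Brion \cite{Br} explained the signs geometrically: they occur in the Schubert expansion of any subvariety with rational singularities.

\subsection{$k$-$K$-Schur functions}

For the affine Grassmannian of $SL_{k+1}$, Schubert classes in $K$-homology are represented by the $k$-$K$-Schur functions $g_\lambda^{(k)}$ \cite{LSS,Mo}. Morse conjectured that these expand with alternating signs in the basis dual to $\{G_\mu\}$. Blasiak, Morse, and Seelinger proved this \cite{BMS}, and Bai and Guo have since shown that $g_\lambda^{(k)}$ is $k$-Schur positive \cite{BG}.

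An affine Schubert variety is a family of finite-dimensional quotients $E$ of the module $\C[t]^{k+1}$, on which $t$ is nilpotent. Its symmetric function records Euler characteristics of bundles built from $E$. Since $\C[t]$ is the path algebra of the quiver with one loop, the same Euler characteristics can be studied for any quiver.

\subsection{Quiver coefficients}

Let $Q$ be a finite quiver with a vector space $E_i=\C^{e_i}$ at each vertex $i$. Set
\[
M_i=\bigoplus_{j\to i}E_j,\qquad V=\bigoplus_i\Hom(M_i,E_i),\qquad \GG=\prod_i GL(E_i),
\]
where $M_i$ has one summand for each arrow into $i$. A \emph{quiver cycle} is an irreducible closed $\GG$-stable subvariety $\Omega\subseteq V$. Throughout, $c$ denotes its codimension.

When $Q$ has no oriented cycle, Buch \cite{B08} showed that there are unique integers $c_\mu(\Omega)$, the \emph{quiver coefficients}, such that
\begin{equation}\label{expansion}
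[\OO_\Omega]=\sum_\mu c_\mu(\Omega)\prod_i G_{\mu^i}(E_i-M_i)
\end{equation}
in the completion of $K_\GG(V)$. Here $\mu=(\mu^i)$ runs over tuples of partitions with $\ell(\mu^i)\leq e_i$, and we write $|\mu|=\sum_i|\mu^i|$. For a single arrow, \eqref{expansion} is the $K$-theoretic Thom-Porteous formula.

\begin{conjecture}[Buch \cite{B08}]\label{conj}
Let $\Omega$ be a quiver cycle for a quiver without oriented cycles.
\begin{enumerate}
\item[(a)] Only finitely many $c_\mu(\Omega)$ are non-zero.
\item[(b)] If $|\mu|=c$, then $c_\mu(\Omega)\geq 0$.
\item[(c)] If $\Omega$ has rational singularities, then $(-1)^{|\mu|-c}c_\mu(\Omega)\geq 0$ for all $\mu$.
\end{enumerate}
\end{conjecture}

\subsection{Coefficients for arbitrary quivers}

We allow oriented cycles, and ask only that the representations in $\Omega$ be nilpotent. This is automatic in the setting of Conjecture~\ref{conj}. Definition~\ref{def} gives integers $c_\mu(\Omega)$ in this generality, along with integers $c_\mu(\Ot)$ for an equivariant resolution of singularities $\rho:\Ot\to\Omega$.

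\begin{theorem}\label{main}
Let $Q$ be any finite quiver and $\Omega$ any nilpotent quiver cycle.
\begin{enumerate}
\item The $c_\mu(\Omega)$ satisfy \eqref{expansion}, and the $c_\mu(\Ot)$ expand $\rho_*[\OO_{\Ot}]$ in the same way.
\item $c_\mu(\Omega)=0$ when $|\mu|<c$, and $c_\mu(\Omega)\geq 0$ when $|\mu|=c$.
\item $(-1)^{|\mu|-c}c_\mu(\Ot)\geq 0$ for all $\mu$.
\item $c_\mu(\Ot)=0$ unless each $\mu^i$ has at most $e_i$ rows and $\dim V$ columns.
\end{enumerate}
If $\Omega$ has rational singularities, then $c_\mu(\Omega)=c_\mu(\Ot)$.
\end{theorem}

Thus parts (b) and (c) of Conjecture~\ref{conj} are true, and part (a) is true when the singularities are rational. Example~\ref{quartic} shows that (a) is false in general. The theorem also applies to nilpotent orbit closures of a cyclic quiver, which are open subsets of affine Schubert varieties.

The proof studies one polynomial $\Phi$, defined as an Euler characteristic on the analog of an affine Schubert variety. One evaluation of $\Phi$ gives the class of $\Omega$. A second gives the class of a variety mapping birationally into a product of Grassmannians, and this controls the signs. An equivariant version of $\Phi$ gives finiteness.

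\subsection{Related work}

Quiver coefficients were introduced by Buch and Fulton \cite{BF} for equioriented quivers of type $A$, and extended to $K$-theory in \cite{B02b}. For those quivers, (b) is a theorem of Knutson, Miller, and Shimozono \cite{KMS}, and (c) is due to Buch \cite{B05} and Miller \cite{Mi}. Buch, Sottile, and Yong \cite{BSY} identified the same numbers with Schubert structure constants.

Beyond that case, \cite{B08} proves the conjecture for type $A_3$, and proves (a) for Dynkin orbit closures with rational singularities. There are residue formulas for Dynkin quivers \cite{Ri,Al}, and formulas in terms of other polynomials for all orientations of type $A$ \cite{KKR}. As far as we know, (b) and (c) were open even for type $A$ with arbitrary orientation.

Several ingredients are borrowed. Framed moduli spaces of quivers are studied in \cite{Re,ER}, and our description of their diagonal follows King and Walter \cite{KW}. Lemma~\ref{brion} is a form of Brion's theorem, proved by his method. Pragacz and Weber \cite{PW} earlier used Grassmannians to prove positivity of Thom polynomials. The degree estimate in \S\ref{finite} is a variant of the Atiyah-Hirzebruch rigidity argument.

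\section{Definitions}

All varieties are complex, and push-forwards are taken in $K$-theory.

\subsection{Grothendieck polynomials of bundles}

Let $E$ and $F$ be vector bundles or representations of ranks $e$ and $r$. By the splitting principle, write $[E]=u_1+\cdots+u_e$ and $[F]=v_1+\cdots+v_r$. For a symmetric power series $f$, let $f(E-F)$ be its image under the substitution
\[
\sum_{j\geq 0}h_jz^j\;\longmapsto\;
\frac{\prod_b\bigl(1-z(1-v_b^{-1})\bigr)}{\prod_s\bigl(1-z(1-u_s^{-1})\bigr)}\,.
\]
This makes sense in the $K$-ring of a variety or in a completed representation ring. It depends only on $[E]-[F]$, and trivial summands do not affect it. We write $\lambda_{-1}(E)=\sum_j(-1)^j[\bigwedge^jE]$. The following facts are from \cite{B02a,B02b}.

\begin{property}\label{facts}
\mbox{}
\begin{enumerate}
\item No variable occurs in $G_\mu$ with exponent larger than $\mu_1$.
\item $G_\mu(-F)=G_{\mu'}(1-v_1,\ldots,1-v_r)$.
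\item $G_\mu(E-F)$ is an integer combination of the $G_\alpha(E)\,G_\beta(-F)$ with $\alpha,\beta\subseteq\mu$.
\item $G_{(r^e)}(E-F)=\lambda_{-1}(E^\vee\otimes F)=\prod_{s,b}(1-v_b/u_s)$.
\item Let $K$ be the tautological subbundle on the Grassmannian $Gr(r,U)$. Then $G_\mu(-K)$ is the class of the structure sheaf of the Schubert variety of codimension $|\mu|$ indexed by $\mu$. If $X_\nu$ is the opposite Schubert variety of dimension $|\nu|$, then
\[
\chi\bigl(G_\mu(-K)\cdot[\OO_{X_\nu}]\cdot[\OO(-1)]\bigr)=\delta_{\mu\nu}\,.
\]
\end{enumerate}
\end{property}

By (2), $G_\mu(-F)=0$ when $\mu_1>r$. By (1), (2), and \eqref{tri}, the $G_\mu(-F)$ with $\mu\subseteq(r^e)$ form a $\Z$-basis for the symmetric polynomials in $v_1,\ldots,v_r$ of degree at most $e$ in each variable.

For tuples indexed by the vertices of $Q$, we abbreviate
\[
G_\mu(E-F)=\prod_iG_{\mu^i}(E_i-F_i),\qquad
\kappa(E,F)=\prod_i\lambda_{-1}(E_i^\vee\otimes F_i)\,.
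\]

\subsection{Nilpotent quiver cycles}

Let $A$ be the path algebra of $Q$ and $J$ the ideal generated by the arrows. Put $m_i=\dim M_i$ and $d=\sum_ie_i$. A representation in $V$ is \emph{nilpotent} if it is annihilated by $J^d$, and a quiver cycle is nilpotent if all its points are.

Hereafter we fix a nilpotent quiver cycle $\Omega$, and a resolution $\rho:\Ot\to\Omega$ obtained by successively blowing up $\GG$-stable subvarieties. The symbol $\Omega'$ stands for either $\Omega$ or $\Ot$. We denote by $[\Omega']$ the push-forward of $[\OO_{\Omega'}]$ to $K_\GG(V)=R(\GG)$, and by $\widehat R(\GG)$ the completion of $R(\GG)$ at its augmentation ideal.

\subsection{Framed representations}\label{framed}

Given a vector $N=(N_i)$ of non-negative integers, let $W_i=\C^{N_i}$. Let $P$ be the projective $A$-module freely generated by the spaces $W_i$, with $W_i$ placed at vertex $i$. Its component at $i$ is
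\begin{equation}\label{P}
P_i=\Bigl(\bigoplus_{j\to i}P_j\Bigr)\oplus W_i\,.
\end{equation}
A point of $V\times\bigoplus_i\Hom(W_i,E_i)$ is \emph{stable} if the induced map of modules $P\to E$ is onto.

The stable points form a principal $\GG$-bundle over a smooth quasi-projective variety $X_N$, whose points are the submodules $L\subseteq P$ with $\dim(P/L)_i=e_i$. The locus where $P/L$ is nilpotent is projective \cite{ER}. The representations $E_i$ and $M_i$ descend to bundles on $X_N$, and there are exact sequences
\begin{equation}\label{taut}
0\to S_i\to M_i\oplus W_i\to E_i\to 0,\qquad r_i:=\rk S_i=m_i+N_i-e_i\,.
\end{equation}
Counting parameters gives $\dim X_N=\sum_ie_ir_i$.

Let $Y'_N$ be the quotient by $\GG$ of the stable part of $\Omega'\times\bigoplus_i\Hom(W_i,E_i)$. We write it as $Y_N$ when $\Omega'=\Omega$ and as $\widetilde Y_N$ when $\Omega'=\Ot$. Call $N$ \emph{admissible} if $Y_N$ is non-empty. This holds when $N_i\geq e_i$ for all $i$, and it persists when $N$ is increased.

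For admissible $N$, the variety $Y_N$ is irreducible, projective, and of codimension $c$ in $X_N$. The blow-ups that produce $\Ot$ descend, so $\widetilde Y_N$ is a smooth projective resolution of $Y_N$.

\section{Quiver coefficients as Euler characteristics}

\subsection{Definition}

Fix an admissible $N$, and let $F_i=v_{i,1}+\cdots+v_{i,r_i}$ be a sum of indeterminates. Set
\begin{equation}\label{Phi}
\Phi_N(F)=\chi\bigl(Y'_N,\,\kappa(E,F)\bigr)\,.
\end{equation}
For each $i$, this is a symmetric polynomial in the $v_{i,b}$, of degree at most $e_i$ in each of them.

\begin{remark}\label{kunneth}
If the $F_i$ are instead bundles of rank $r_i$ on a smooth variety $T$, the projection formula shows that $\Phi_N(F)$ is the push-forward of $\kappa(E,F)$ along $Y'_N\times T\to T$.
\end{remark}

The dependence on $N$ is governed by a cancellation rule, which we state equivariantly for use in \S\ref{finite}. Let $\epsilon_i$ be the unit vector at $i$.

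\begin{lemma}\label{cancel}
Let a torus act on the spaces $W_j$, and enlarge $W_i$ by a line of character $w$. Let $F+w\epsilon_i$ be the tuple obtained by adding $w$ to $F_i$. Then the equivariant Euler characteristics satisfy
\[
\chi\bigl(Y'_{N+\epsilon_i},\,\kappa(E,F+w\epsilon_i)\bigr)=\chi\bigl(Y'_N,\,\kappa(E,F)\bigr)\,.
\]
\end{lemma}

\begin{proof}
The map from the new line to $E_i$ is an invariant section of $E_i\otimes w^{-1}$ on $Y'_{N+\epsilon_i}$, with zero scheme $Y'_N$. Before dividing by $\GG$, this section is the projection onto a linear factor, so it is regular. Hence $[\OO_{Y'_N}]=\lambda_{-1}(E_i^\vee\otimes w)$, which is the extra factor in $\kappa(E,F+w\epsilon_i)$.
\end{proof}

\begin{definition}\label{def}
The integers $c_\mu(\Omega')$ are defined by
\begin{equation}\label{defc}
\Phi_N(F)=\sum_{\mu\,:\;\mu^i\subseteq(r_i^{e_i})}c_\mu(\Omega')\,G_\mu(-F)\,.
\end{equation}
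\end{definition}

By Lemma~\ref{cancel} with $w=1$, the coefficient $c_\mu(\Omega')$ does not change when $N$ grows. It is therefore defined for every $\mu$ with $\ell(\mu^i)\leq e_i$, and we set it to zero for all other $\mu$. The sum in \eqref{defc} may then be taken over all $\mu$, since the added terms vanish.

\begin{property}\label{rational}
If $\Omega$ has rational singularities, then $c_\mu(\Omega)=c_\mu(\Ot)$.
\end{property}

\begin{proof}
By flat base change, $[\OO_{\widetilde Y_N}]$ pushes forward to $[\OO_{Y_N}]$. The two polynomials \eqref{Phi} then agree by the projection formula.
\end{proof}

\subsection{Retrieving $k$-$K$-Schur functions}

The next two items show where Definition~\ref{def} comes from. They are not used in the proof of Theorem~\ref{main}.

\begin{remark}
Let $Q$ have a loop at a vertex $0$, and $k+1$ further vertices, each of dimension one and with one arrow to $0$. Take $N_0=0$ and $N_j=1$ otherwise. Then $X_N$ parametrizes the quotients of $\C[t]^{k+1}$ of dimension $e_0$.

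An affine Schubert variety is stable under the diagonal torus, so it equals $Y_N$ for a suitable $e_0$ and $\Omega$. Under the isomorphism of \cite{LSS}, the structure sheaf of the Schubert variety indexed by $\lambda$ becomes $\sum_{\nu\leq\lambda}g_\nu^{(k)}$, summed over a Bruhat interval. In these terms, \eqref{Phi} is the Hall pairing of this symmetric function with the kernel $\kappa$.
\end{remark}

\begin{example}\label{loop}
Let $Q$ be a single loop. Let $\Omega$ be the closure of the nilpotent orbit whose Jordan type has columns $a_1\geq\cdots\geq a_\ell$. Then $Y_N$ is an affine Schubert variety, and so has rational singularities. It is resolved by the variety of chains $P=L_0\supset\cdots\supset L_\ell$ with $tL_{j-1}\subseteq L_j$ and $\dim L_{j-1}/L_j=a_j$.

Step $j$ of this tower chooses a quotient of the bundle $L_{j-1}/tL_{j-1}$, whose $K$-class is that of a trivial bundle of rank $N$. By the Thom-Porteous formula of \cite{B02b}, the step contributes a factor $G_{(a_j^{a_j})}(-F)$ to \eqref{Phi}. Therefore
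\[
\sum_\mu c_\mu(\Omega)\,G_\mu=\prod_{j=1}^\ell G_{(a_j^{a_j})}\,.
\]
This is the counterpart of the $k$-rectangle factorization in \cite{Ta}.
\end{example}

\subsection{Retrieving Buch's coefficients}

We now prove Theorem~\ref{main}(1). Since the expansion \eqref{expansion} is unique when $Q$ has no oriented cycle, it will follow that our $c_\mu(\Omega)$ are Buch's in that case.

\begin{lemma}\label{diagonal}
Mark bundles pulled back from the two factors of $X_N\times X_N$ by $'$ and $''$. The diagonal is the zero scheme of a regular section of a vector bundle with class $\sum_i[\Hom(S''_i,E'_i)]$.
\end{lemma}

\begin{proof}
Let $\phi_i:M_i\to E_i$ and $\iota_i:W_i\to E_i$ be the universal maps. A tuple of maps $h_j:E''_j\to E'_j$ induces maps $h_{M_i}:M''_i\to M'_i$. Define
\[
\delta:\bigoplus_i\Hom(E''_i,E'_i)\to\bigoplus_i\Hom(M''_i\oplus W_i,E'_i),\qquad
\delta(h)_i=(h_i\phi''_i-\phi'_ih_{M_i},\;h_i\iota''_i)\,.
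\]
At any point, an element of the kernel is a map of modules that kills a generating set. So $\delta$ is injective on fibers, and its cokernel is a vector bundle. By \eqref{taut}, this bundle has the stated class, and its rank is $\dim X_N$.

Let $s$ be the image of $(0,\iota'_i)_i$ in the cokernel. Over any scheme, $s$ vanishes exactly when there is a map of modules $h:E''\to E'$ with $h\iota''=\iota'$. Such an $h$ is onto by stability, and is thus an isomorphism. The zero scheme of $s$ is therefore the diagonal. Its codimension equals the rank of the bundle, so $s$ is regular.
\end{proof}

\begin{proposition}\label{formula}
In $\widehat R(\GG)$, we have $[\Omega']=\sum_\mu c_\mu(\Omega')\,G_\mu(E-M)$.
\end{proposition}

\begin{proof}
The diagonal is flat over the first factor. The Koszul complex from Lemma~\ref{diagonal} therefore pulls back to a resolution of the graph of $Y'_N\to X_N$ in $Y'_N\times X_N$. So this graph has class $\kappa(E',S'')$.

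By Remark~\ref{kunneth}, \eqref{defc}, and \eqref{taut}, the push-forward of $[\OO_{Y'_N}]$ to $X_N$ is
\[
\Phi_N(S)=\sum_\mu c_\mu(\Omega')\,G_\mu(-S)=\sum_\mu c_\mu(\Omega')\,G_\mu(E-M)\,.
\]
By flat base change, this push-forward is also the image of $[\Omega']$ under the map $\widehat R(\GG)\to K(X_N)$. The two sides of the proposition thus have the same image for every admissible $N$.

Now restrict to the open subset of $X_N$ where every $\iota_i$ is onto. It is a vector bundle over the product of the Grassmannians of rank $e_i$ quotients of $W_i$. The ring $\widehat R(\GG)$ consists of symmetric power series in the variables $1-u^{-1}$, for $u$ a weight of some $E_i$. A series that vanishes in the $K$-ring of this product has order greater than $\min_i(N_i-e_i)$. Letting $N$ grow proves the claim.
\end{proof}

\section{An alternate characterization and the signs}

\subsection{Schubert characterization}

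Fix an admissible $N$. Let $U_i\subseteq P_i$ be the span of the images of the $W_j$ under paths of length at most $d$. Set
\[
\Gr=\prod_iGr(r_i,U_i)\,,
\]
with tautological subbundles $K_i$. The idea is to replace a submodule $L\subseteq P$ by a general space of generators for it.

\begin{theorem}\label{schubert}
There is an irreducible projective variety $Z$, smooth if $\Omega'=\Ot$, and a map $p:Z\to\Gr$ that is birational onto a subvariety of codimension $c$, such that
\[
p_*[\OO_Z]=\sum_\mu c_\mu(\Omega')\,G_\mu(-K)\,.
\]
\end{theorem}

\begin{proof}
Consider a point of $Y'_N$ with associated submodule $L$. Nilpotence gives $J^dP\subseteq L$, so each $E_j$ is spanned by the images of paths of length less than $d$. By \eqref{P}, the natural map $U_i\to M_i\oplus W_i$ is therefore onto. In particular $\dim U_i\geq r_i+e_i$. The kernel $C_i$ of $U_i\to E_i$ is then a vector bundle on $Y'_N$ that surjects onto $S_i$.

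Define
\[
Z=\{(y,K)\in Y'_N\times\Gr\;:\;K_i\subseteq C_i\text{ for all }i\}\,.
\]
This is a product of Grassmann bundles over $Y'_N$. It is irreducible and projective, and it is smooth when $Y'_N$ is.

The variety $Z$ is the zero scheme of the natural section of $\bigoplus_i\Hom(K_i,E_i)$. Locally on $Y'_N$, the surjections $U_i\to E_i$ can be made constant, which shows that the section is regular. Hence $[\OO_Z]=\kappa(E,K)$. If $p$ denotes the projection to $\Gr$, the formula for $p_*[\OO_Z]$ follows from Remark~\ref{kunneth} and \eqref{defc}. Moreover,
\[
\dim Z=(\dim X_N-c)+\dim\Gr-\sum_ie_ir_i=\dim\Gr-c\,.
\]

It remains to show that $p$ is injective on a dense open set. Since $C_i\to S_i$ is onto and $\rk S_i=r_i$, the locus where every $K_i\to S_i$ is an isomorphism is open and dense in $Z$. The kernel of $P_i\to M_i\oplus W_i$ is $\bigoplus_{j\to i}L_j=(JL)_i$, and so $S_i=(L/JL)_i$. On our open locus we thus have $L=AK+JL$, where $AK$ is the submodule generated by the $K_i$. Iterating,
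\[
L=AK+J^dL\subseteq AK+J^dP\subseteq L\,.
\]
So $L=AK+J^dP$ is determined by $K$. Since $Y'_N\to Y_N$ is birational, this finishes the proof.
\end{proof}

Theorem~\ref{main}(2) is an immediate consequence. Let $X_\mu\subseteq\Gr$ be the product of the opposite Schubert varieties $X_{\mu^i}$. It has dimension $|\mu|$.

\begin{corollary}\label{count}
If $|\mu|<c$, then $c_\mu(\Omega)=0$. If $|\mu|=c$ and $N$ is large, then $c_\mu(\Omega)$ is the number of points in which $p(Z)$ meets a general translate of $X_\mu$.
\end{corollary}

\begin{proof}
Take $\Omega'=\Omega$. Since $p$ is birational onto its image, $p_*[\OO_Z]$ differs from $[\OO_{p(Z)}]$ by classes supported in codimension greater than $c$. Its Schubert expansion therefore begins in codimension $c$, with the coefficients of the cohomology class of $p(Z)$. These count intersection points by Kleiman's transversality theorem \cite{Kl}.
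\end{proof}

\subsection{Alternating signs}

We have no control over the singularities of $p(Z)$, so we need Brion's theorem for a map rather than a subvariety.

\begin{lemma}\label{brion}
Let $Z$ be a smooth irreducible projective variety, and let $p:Z\to\Gr$ be generically finite onto a subvariety of codimension $c$. If $p_*[\OO_Z]=\sum_\mu b_\mu\,G_\mu(-K)$, then $(-1)^{|\mu|-c}b_\mu\geq 0$.
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the product of the Pl\"ucker line bundles, which is ample on $\Gr$. Choose a projective resolution $D\to X_\mu$. Schubert varieties have rational singularities, so $[\OO_D]$ pushes forward to $[\OO_{X_\mu}]$.

Compose $D\to\Gr$ with a general element of $\prod_iGL(U_i)$. By Kleiman's theorem, $B=Z\times_\Gr D$ is either empty or smooth of pure dimension $|\mu|-c$. It is the inverse image of the diagonal of $\Gr\times\Gr$ in the smooth variety $Z\times D$, and it has the expected codimension. Hence the class of the diagonal pulls back to $[\OO_B]$, and Property~\ref{facts}(5) gives
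\[
b_\mu=\chi\bigl(\Gr,\;p_*[\OO_Z]\cdot[\OO_{X_\mu}]\cdot[\mathcal L^{-1}]\bigr)=\chi(B,\mathcal L^{-1})\,.
\]

Choose proper closed subsets $Z_0\subset Z$ and $D_0\subset D$ outside of which the maps to $\Gr$ have finite fibers. By Kleiman's theorem again, $Z_0\times_\Gr D$ and $Z\times_\Gr D_0$ have dimension less than $|\mu|-c$. So every component of $B$ maps generically finitely to $\Gr$, and $\mathcal L$ is nef and big on it.

The Kawamata-Viehweg theorem \cite[Theorem 4.3.1]{La} now gives $H^j(B,\mathcal L^{-1})=0$ for $j<\dim B$. By Serre duality,
\[
(-1)^{|\mu|-c}\,b_\mu=\dim H^0(B,\omega_B\otimes\mathcal L)\geq 0\,.\qedhere
\]
\end{proof}

Theorem~\ref{main}(3) follows by applying Lemma~\ref{brion} to Theorem~\ref{schubert}, with $\Omega'=\Ot$ and with $N$ so large that $\mu^i_1\leq r_i$ for all $i$.

\section{Finiteness}\label{finite}

In this section $\Omega'=\Ot$. We collect the coefficients in the series
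\[
H=\sum_\mu c_\mu(\Ot)\prod_iG_{\mu^i}\,,
\]
which has one alphabet for each vertex. By \eqref{defc}, $H(-F)=\Phi_N(F)$. To bound the first part of $\mu^i$, we add one variable to the $i$th alphabet and bound its degree.

Fix $i$ and an admissible $N$. Enlarge $W_i$ by a line on which $\C^*$ acts through its standard character $w$, and let $\C^*$ act trivially on the original $W_j$. For $F_j$ of rank $r_j+\delta_{ij}$, consider the equivariant Euler characteristic
\[
\Psi_N(w,F)=\chi\bigl(\widetilde Y_{N+\epsilon_i},\,\kappa(E,F)\bigr)\,.
\]
It is a Laurent polynomial in $w$.

\begin{lemma}\label{super}
$\Psi_N(w,F)=H(w\epsilon_i-F)$.
\end{lemma}

\begin{proof}
Let $\Delta_N$ be the difference of the two sides, viewed as a power series in $1-w^{-1}$ and the $1-v_{j,b}^{-1}$. Set $v_{i,b}=w$ for some $b$. By Lemma~\ref{cancel}, the left side becomes $\Phi_N$ of the remaining variables, and so does the right side.

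Thus $\Delta_N$ is divisible by the $r_i+1$ distinct linear forms $(1-w^{-1})-(1-v_{i,b}^{-1})$, and its order exceeds $r_i$. Lemma~\ref{cancel}, applied to a trivial character, also shows that $\Delta_N$ is obtained from $\Delta_{N+\epsilon_i}$ by setting one $v_{i,b}$ equal to $1$. So the order of $\Delta_N$ is arbitrarily large, and $\Delta_N=0$.
\end{proof}

\begin{lemma}\label{degree}
$\Psi_N(w,F)$ is a polynomial in $w^{-1}$ of degree at most $\dim V$.
\end{lemma}

\begin{proof}
Since $\widetilde Y_{N+\epsilon_i}$ is smooth and projective, the localization formula \cite{Th} gives
\begin{equation}\label{loc}
\Psi_N=\sum_B\chi\Bigl(B,\;\frac{\kappa(E,F)}{\lambda_{-1}(\mathcal N^\vee)}\Bigr)\,,
\end{equation}
where $B$ runs over the components of the fixed locus and $\mathcal N$ is the normal bundle of $B$.

Fix $B$. Each $E_j$ is a quotient of $P_j$, so its weights on $B$ are $1$ and $w$. Let $a_j\leq e_j$ be the multiplicity of $w$. Then $\kappa(E,F)$ restricts to a polynomial in $w^{-1}$ of degree at most $\sum_ja_j(r_j+\delta_{ij})$.

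A line summand $\ell\otimes w^m$ of $\mathcal N$, with $m\neq 0$, contributes the factor $(1-\ell^{-1}w^{-m})^{-1}$. This factor is regular at $w=0$ and at $w=\infty$, and it vanishes at $w=0$ when $m>0$. So every term of \eqref{loc} is regular at $\infty$, and $\Psi_N$ is a polynomial in $w^{-1}$.

To bound the pole at $0$, we count normal directions of weight $w$. The description of $\widetilde Y_{N+\epsilon_i}$ as a quotient shows that its tangent bundle has class
\[
[\mathcal A]+\sum_j[\Hom(W_j,E_j)]+[E_i\otimes w^{-1}]-\sum_j[\End(E_j)]\,,
\]
where $\mathcal A$ is the vector bundle descended from the tangent bundle of $\Ot$. The weight $w$ therefore occurs in $\mathcal N$ at least $\sum_ja_jN_j-\sum_ja_j(e_j-a_j)$ times. Since $r_j=m_j+N_j-e_j$, the order of the pole at $0$ is at most
\[
\sum_ja_j(r_j+\delta_{ij}-N_j+e_j-a_j)=\sum_ja_j(m_j+\delta_{ij}-a_j)\leq\sum_je_jm_j=\dim V\,.\qedhere
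\]
\end{proof}

\begin{proposition}
If $c_\mu(\Ot)\neq 0$, then $\mu^i_1\leq\dim V$ for all $i$.
\end{proposition}

\begin{proof}
Add a variable $x$ to the $i$th alphabet of $H$, and write the result as $\sum_ax^aH_a$. Taking $x=1-w^{-1}$, Lemmas~\ref{super} and~\ref{degree} give $H_a(-F)=0$ for $a>\dim V$. The ranks of the $F_j$ can be made arbitrarily large, so $H_a=0$ for these $a$. Thus no variable of the $i$th alphabet has exponent above $\dim V$ in $H$.

By Property~\ref{facts}(1), the same holds for the sum of those terms of $H$ with $\mu^i_1>\dim V$. Suppose this sum is non-zero. By \eqref{tri}, its lowest homogeneous part is a non-zero combination of products $\prod_js_{\mu^j}$ with $\mu^i_1>\dim V$. The lexicographically largest $\mu$ occurring there contributes the monomial with exponent $\mu$, and no other term cancels it. This is a contradiction.
\end{proof}

This proves Theorem~\ref{main}(4). With Property~\ref{rational}, the proof of Theorem~\ref{main} is complete. The next example shows that neither finiteness nor the signs survive without a hypothesis on singularities.

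\begin{example}\label{quartic}
Let $Q$ have three arrows from vertex $1$ to vertex $2$, and let $e_1=e_2=1$. Take $\Omega\subset V=\C^3$ to be the cone over a smooth plane quartic. With $v=[E_1]$ and $u=[E_2]$, we have
\[
[\OO_\Omega]=1-(v/u)^4,\qquad G_{(4)}(E_2-M_2)=(1-u^{-1})(1-v/u)^3\,,
\]
the latter by Property~\ref{facts}(4). Hence $[\OO_\Omega]+v\,G_{(4)}(E_2-M_2)$ has degree at most $3$ in $u^{-1}$.

The polynomials $G_{(a)}(E_2-M_2)$ with $0\leq a\leq 3$ also have degree at most $3$ in $u^{-1}$, and they reduce to $(1-u^{-1})^a$ at $v=1$. They therefore span all such polynomials over $\Z[[1-v^{-1}]]$. So the coefficient of $G_{(4)}(E_2-M_2)$ in \eqref{expansion} is
\[
-v=-\sum_{j\geq 0}(1-v^{-1})^j=-\sum_{j\geq 0}G_{(j)}(E_1)\,.
\]
Thus $c_{(j),(4)}(\Omega)=-1$ for every $j$, contrary to Conjecture~\ref{conj}(a).
\end{example}

\section{Dynkin quivers and affine Grothendieck polynomials}

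Orbit closures have rational singularities for Dynkin quivers of types $A$ and $D$ \cite{BZ1,BZ2}. The same is true of nilpotent orbit closures for an oriented cycle, because they are open in affine Schubert varieties \cite[\S 11]{Lu} and those have rational singularities \cite[Theorem 8.2.2]{Ku}. Theorem~\ref{main} therefore gives the following.

\begin{corollary}
For every Dynkin quiver, in any orientation, the coefficients $c_\mu(\Omega)$ with $|\mu|=c$ are non-negative. For orbit closures of types $A$ and $D$, and for nilpotent orbit closures of an oriented cycle, \eqref{expansion} is a finite sum with alternating signs.
\end{corollary}

Our last application is to torus-stable subvarieties of Grassmannians. Let $T=(\C^*)^n$ act on $\C^n$ with characters $t_1,\ldots,t_n$. Let $S$ be the tautological kernel on the Grassmannian of rank $e$ quotients of $\C^n$.

\begin{corollary}\label{torus}
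Let $\Pi$ be an irreducible $T$-stable closed subvariety of this Grassmannian, of codimension $c$ and with rational singularities. In $T$-equivariant $K$-theory, there is a finite expansion
\[
[\OO_\Pi]=\sum_{\mu,a}(-1)^{|\mu|+|a|-c}\,b_{\mu,a}\,G_\mu(-S)\prod_{j=1}^n(1-t_j^{-1})^{a_j}
\]
with non-negative integers $b_{\mu,a}$.
\end{corollary}

\begin{proof}
Take the quiver with a sink of dimension $e$ and $n$ sources of dimension one, each joined to the sink by one arrow. The Grassmannian is the quotient by $GL_e$ of the open set of surjective maps in $V$. Let $\Omega$ be the closure of the inverse image of $\Pi$.

On this open set $\Omega$ has rational singularities, so $[\Ot]$ restricts to $[\OO_\Pi]$. In Proposition~\ref{formula}, the sink contributes $G_\mu(-S)$ and the $j$th source contributes a power of $1-t_j^{-1}$. Now apply parts (3) and (4) of Theorem~\ref{main}.
\end{proof}

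Positroid varieties satisfy these hypotheses \cite{KLS}. He and Lam \cite{HL} showed that their equivariant classes are restrictions of affine Schubert classes, and that their ordinary classes are represented by affine stable Grothendieck polynomials. Corollary~\ref{torus} thus gives an alternating expansion of the equivariant versions of these polynomials on a Grassmannian. Unlike the expansion in equivariant Schubert classes \cite{AGM}, it does not depend on an ordering of the coordinates.

\section{Computability}

Suppose $Q$ has no oriented cycle and $\Omega$ has rational singularities. Then the bound in Theorem~\ref{main}(4) reduces the passage from $[\OO_\Omega]$ to the full list of quiver coefficients to finite linear algebra.

Our proofs interpret the coefficients as numbers of points and dimensions of spaces of sections. They do not give a tableau rule, and finding one for general quivers remains a problem. In type $E$, we prove the signs and finiteness for $\rho_*[\OO_{\Ot}]$. They transfer to $[\OO_\Omega]$ whenever the orbit closure has rational singularities, which we do not establish here.

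\begin{thebibliography}{99}

\bibitem{Al} J. Allman, \emph{Grothendieck classes of quiver cycles as iterated residues}, Michigan Math. J. 63 (2014).

\bibitem{AGM} D. Anderson, S. Griffeth, and E. Miller, \emph{Positivity and Kleiman transversality in equivariant $K$-theory of homogeneous spaces}, J. Eur. Math. Soc. 13 (2011).

\bibitem{BG} H. Bai and P. L. Guo, \emph{$K$-$k$-Schur functions are $k$-Schur positive}, arXiv:2610.01708.

\bibitem{BMS} J. Blasiak, J. Morse, and G. H. Seelinger, \emph{$K$-theoretic Catalan functions}, Adv. Math. 404 (2022).

\bibitem{BZ1} G. Bobi\'nski and G. Zwara, \emph{Normality of orbit closures for Dynkin quivers of type $A_n$}, Manuscripta Math. 105 (2001).

\bibitem{BZ2} G. Bobi\'nski and G. Zwara, \emph{Schubert varieties and representations of Dynkin quivers}, Colloq. Math. 94 (2002).

\bibitem{Br} M. Brion, \emph{Positivity in the Grothendieck group of complex flag varieties}, J. Algebra 258 (2002).

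\bibitem{B02a} A. S. Buch, \emph{A Littlewood-Richardson rule for the $K$-theory of Grassmannians}, Acta Math. 189 (2002).

\bibitem{B02b} A. S. Buch, \emph{Grothendieck classes of quiver varieties}, Duke Math. J. 115 (2002).

\bibitem{B05} A. S. Buch, \emph{Alternating signs of quiver coefficients}, J. Amer. Math. Soc. 18 (2005).

\bibitem{B08} A. S. Buch, \emph{Quiver coefficients of Dynkin type}, Michigan Math. J. 57 (2008).

\bibitem{BF} A. S. Buch and W. Fulton, \emph{Chern class formulas for quiver varieties}, Invent. Math. 135 (1999).

\bibitem{BSY} A. S. Buch, F. Sottile, and A. Yong, \emph{Quiver coefficients are Schubert structure constants}, Math. Res. Lett. 12 (2005).

\bibitem{ER} J. Engel and M. Reineke, \emph{Smooth models of quiver moduli}, Math. Z. 262 (2009).

\bibitem{HL} X. He and T. Lam, \emph{Projected Richardson varieties and affine Schubert varieties}, Ann. Inst. Fourier 65 (2015).

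\bibitem{KW} A. D. King and C. H. Walter, \emph{On Chow rings of fine moduli spaces of modules}, J. Reine Angew. Math. 461 (1995).

\bibitem{KKR} R. Kinser, A. Knutson, and J. Rajchgot, \emph{Three combinatorial formulas for type $A$ quiver polynomials and $K$-polynomials}, Duke Math. J. 168 (2019).

\bibitem{Kl} S. L. Kleiman, \emph{The transversality of a general translate}, Compositio Math. 28 (1974).

\bibitem{KLS} A. Knutson, T. Lam, and D. E. Speyer, \emph{Positroid varieties: juggling and geometry}, Compos. Math. 149 (2013).

\bibitem{KMS} A. Knutson, E. Miller, and M. Shimozono, \emph{Four positive formulae for type $A$ quiver polynomials}, Invent. Math. 166 (2006).

\bibitem{Ku} S. Kumar, \emph{Kac-Moody groups, their flag varieties and representation theory}, Birkh\"auser, 2002.

\bibitem{LSS} T. Lam, A. Schilling, and M. Shimozono, \emph{$K$-theory Schubert calculus of the affine Grassmannian}, Compos. Math. 146 (2010).

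\bibitem{La} R. Lazarsfeld, \emph{Positivity in algebraic geometry I}, Springer, 2004.

\bibitem{Lu} G. Lusztig, \emph{Canonical bases arising from quantized enveloping algebras}, J. Amer. Math. Soc. 3 (1990).

\bibitem{Mi} E. Miller, \emph{Alternating formulas for $K$-theoretic quiver polynomials}, Duke Math. J. 128 (2005).

\bibitem{Mo} J. Morse, \emph{Combinatorics of the $K$-theory of affine Grassmannians}, Adv. Math. 229 (2012).

\bibitem{PW} P. Pragacz and A. Weber, \emph{Positivity of Schur function expansions of Thom polynomials}, Fund. Math. 195 (2007).

\bibitem{Re} M. Reineke, \emph{Framed quiver moduli, cohomology, and quantum groups}, J. Algebra 320 (2008).

\bibitem{Ri} R. Rim\'anyi, \emph{Quiver polynomials in iterated residue form}, J. Algebraic Combin. 40 (2014).

\bibitem{Ta} M. Takigiku, \emph{A Pieri formula and a factorization formula for sums of $K$-theoretic $k$-Schur functions}, Algebr. Comb. 2 (2019).

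\bibitem{Th} R. W. Thomason, \emph{Une formule de Lefschetz en $K$-th\'eorie \'equivariante alg\'ebrique}, Duke Math. J. 68 (1992).

\end{thebibliography}

\end{document}
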